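\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\He}{\mathrm{He}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{\Large Sharp Constants for Sampling on the Sphere by Orthogonal Subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove two asymptotically exact results. The first is the large deviation rate for sampling an arbitrary small subset of the sphere by a random half-dimensional subspace together with its orthogonal complement. Caps are asymptotically extremal, and this determines the best constants in a conjecture of Grupel. The second is that the Vector in Subspace Problem with error $p$ has communication complexity $(1+o(1))\Phi^{-1}(1-p)\sqrt{n/2}/\log 2$, where $\Phi$ is the normal distribution function. Thus Raz's one-way protocol is optimal among two-way protocols up to a factor $1+o(1)$.
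\end{abstract}

\section{Introduction}

In the Vector in Subspace Problem ({\it VSP}), Alice holds $\theta\in S^{n-1}$ and Bob holds a subspace $H\subseteq\R^n$ of dimension $n/2$. They are promised that $\theta$ lies in $H$ or in $H^\perp$, and must decide which. Throughout, $n$ is even and logarithms are natural. Protocols are classical and two-way, with public coins and Borel message functions. Their cost is the number of bits sent in the worst case.

The problem goes back to Kremer \cite{kremer}, and one message of $O(\log n)$ qubits solves it. Raz \cite{raz} gave a classical protocol of cost $O(\sqrt n)$. Klartag and Regev \cite{kr} proved a lower bound of $\Omega(n^{1/3})$, and Grupel \cite{grupel} proved $\Omega(\sqrt n)$ for protocols of bounded total rank. Wang \cite{wang} recently removed the rank restriction, so the complexity is $\Theta(\sqrt n)$. Wang's key estimate concerns an average over a complete partition into rectangles.

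The bounds of \cite{kr,grupel} come instead from sampling theorems for a single set. Let $\sigma$ and $\sigma_H$ be the uniform probability measures on $S^{n-1}$ and $S^{n-1}\cap H$. For a probability density $f$ with respect to $\sigma$, put
$$I_+(H)=\int f\,d\sigma_H,\qquad I_-(H)=\int f\,d\sigma_{H^\perp}.$$
Klartag and Regev showed that if $f=1_A/\sigma(A)$ and $\sigma(A)\ge Ce^{-cn^{1/3}}$, then $|I_+-1|\le0.1$ outside a set of subspaces of measure $e^{-c'n^{1/3}}$. The exponent $1/3$ is sharp, and they proposed using $H$ and $H^\perp$ together. Grupel formulated this as follows.

\begin{conjecture}[\cite{grupel}]\label{conj}
There are $C,c,c'>0$ such that, whenever $\sigma(A)\ge e^{-c\sqrt n}$, the density $f=1_A/\sigma(A)$ satisfies $\bP_H(\sqrt{I_+I_-}<0.9)\le Ce^{-c'\sqrt n}$ for a uniformly random $H$.
\end{conjecture}

The main theorem of \cite{grupel} proves this bound for densities $f\le e^{c\sqrt n}$ that depend on at most $c\sqrt n$ coordinates. We treat all densities, allow any level $e^{-\lambda}$ in place of $0.9$, and find the exact rate.

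\begin{theorem}\label{thm:main}
For all $\lambda>\eta>0$ there is $L_0$ such that the following holds for all $L\ge L_0$ and all even $n$. Every probability density $f\le e^L$ on $S^{n-1}$ satisfies
$$\bP_H\left(\sqrt{I_+I_-}<e^{-\lambda}\right)\le\exp\left(-\frac{(\lambda-\eta)n-L^2}{4L}\right).$$
If $L^2\le\lambda n$ and $f$ is the normalized indicator of a cap of measure $e^{-L}$, then
$$\bP_H\left(\sqrt{I_+I_-}<e^{-\lambda}\right)\ge\exp\left(-\frac{(\lambda+\eta)n-L^2}{4L}\right).$$
\end{theorem}

Taking $L=c\sqrt n$ gives the following.

\begin{corollary}
Let $\lambda_0=\log(10/9)$. For even $n$, Conjecture \ref{conj} holds with any $c<\sqrt{\lambda_0}=0.3245\ldots$ and any $c'<(\lambda_0-c^2)/(4c)$. It fails if $c'>(\lambda_0-c^2)/(4c)$.
\end{corollary}

The proof cuts a rectangle of vectors and subspaces into pieces with sub-Gaussian marginals, at a negligible cost in measure. An entropy argument shows that the centered Hermite coefficients of such a piece are roughly the square root of the usual hypercontractive bound. After one more cut, this growth bound forces the coefficients on Bob's side to be asymptotically those of a Gaussian measure. We can then compute the averages of $I_\pm$ over a piece up to a factor $1+o(1)$.

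Sub-Gaussian decompositions, and bounds on the Hermite tensors of their components, are central in Wang's proof \cite{wang}. They are related to the cleanup procedure of Girish, Sinha, Tal and Wu \cite{gstw}. Lemmas \ref{lem:hermite} and \ref{lem:extract} are our versions of these ideas. The use of hypercontractivity for VSP comes from \cite{kr}, and the Cauchy--Schwarz cancellation between $H$ and $H^\perp$ comes from \cite{grupel}. The new step is to identify the limit, which is what gives sharp constants. The same computation determines the complexity of VSP.

\begin{theorem}\label{thm:vsp}
Fix $0<p<1/2$, and let $\Phi$ be the standard normal distribution function. The least cost of a protocol for VSP with error at most $p$ on every input is
$$(1+o(1))\,\frac{\Phi^{-1}(1-p)}{\log 2}\sqrt{\frac n2}.$$
A one-way protocol attains this bound.
\end{theorem}

For $p=1/3$ this is $(0.4394\ldots+o(1))\sqrt n$ bits. In \S\ref{sec:app} we state the formula for the pieces and deduce the lower bound in Theorem \ref{thm:vsp}. In \S\ref{sec:proofs} we prove the formula and Theorem \ref{thm:main}. Appendix \ref{app:protocol} analyzes the protocol, and Appendix \ref{app:est} contains the explicit computations.

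\section{Applications to VSP}\label{sec:app}

Let $\sigma_G$ be the Haar probability measure on the Grassmannian $G_{n/2}$, and let $H\sim\sigma_G$. Let $x_+$ and $x_-$ be uniform unit vectors in $H$ and $H^\perp$, each multiplied by an independent $\chi_n$ variable. Both are standard Gaussian vectors. For $t\in[-1,1]$, let $\mu_t$ be the law of $(\theta,H)$, where $\theta$ is the direction of
$$\sqrt{|t|}\,x_{\operatorname{sign}t}+\sqrt{1-|t|}\,G$$
and $G$ is an independent standard Gaussian vector. Every $\mu_t$ has marginals $\sigma$ and $\sigma_G$. The measure $\mu_0$ is their product, and $\mu_{\pm1}$ are supported on the two cases of the promise.

\begin{proposition}\label{prop:pieces}
Fix $K\ge1$ and $0<\eps<1$. Let $L\to\infty$ with $L\le K\sqrt n$, and put $N=n/L$. For every probability density $f\le e^{KL}$ on $S^{n-1}$ there is a set $A$ with $\int_Af\,d\sigma\ge e^{-\eps L}$ such that $f_A=f1_A/\int_Af\,d\sigma$ has the following property.

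Every $B_0\subseteq G_{n/2}$ with $\sigma_G(B_0)\ge e^{-KN}$ has a subset $B$ with $\sigma_G(B)\ge e^{-\eps N}\sigma_G(B_0)$, for which there are numbers $u\ge0$, $\delta\in\R$ and real random variables $Z,V$ such that:
\begin{enumerate}
\item[(a)] For each fixed $t\in[-1,1]$, we have $\E_{\mu_t}[f_A(\theta)\mid H\in B]=(1+o(1))\,\E e^{tZ-t^2V/2}$.
\item[(b)] $|Z-u\delta|$ and $|V|$ have bounded exponential moments of every fixed order.
\item[(c)] Put $\ell_A=\log\norm{f_A}_\infty$ and $\ell_B=-\log\sigma_G(B)$. Then $u\le\ell_A+o(L)$, $n\delta^2/4\le\ell_B+O(1)$, and with probability $1-o(1)$,
$$V\le u\delta^2+\frac{4u(\ell_A+\ell_B)-2u^2}{n}+o(1).$$
\end{enumerate}
All bounds and error terms are uniform in $f$ and $B_0$.
\end{proposition}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:vsp}]
Fix the coins and append the answer to the transcript. It suffices to prove that, for fixed $c>0$, a labeled partition of $S^{n-1}\times G_{n/2}$ into at most $e^{c\sqrt n}$ rectangles errs with probability at least $\Phi(-\sqrt2c)-o(1)$ under $(\mu_1+\mu_{-1})/2$.

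Take $L=N=\sqrt n$ and $K=2c+3$. In each rectangle, apply Proposition \ref{prop:pieces} repeatedly to the normalized indicator of what remains of Alice's side, until the remainder has measure below $e^{-(c+1)\sqrt n}$. This gives at most $e^{(2c+2)\sqrt n}$ sets $A$ in all. For each of them, remove sets $B$ from Bob's side until the remainder has measure below $e^{-K\sqrt n}$. Since the marginals are uniform, the pieces $A\times B$ cover all but $2e^{-\sqrt n}$ of every $\mu_t$.

Choose a piece with probability proportional to its $\mu_0$-measure, and then draw its pair $(Z,V)$. By (a),
\begin{equation}\label{eq:mass}
\E e^{tZ-t^2V/2}\to1\qquad(-1\le t\le1),
\end{equation}
and the error probability is at least $\frac12\E e^{-|Z|-V/2}-o(1)$.

The original rectangles of measure below $e^{-(c+\eps)\sqrt n}$ have total $\mu_0$-measure $o(1)$. A set $A$ or $B$ can have relative measure below $e^{-2\eps\sqrt n}$ in its side only if it was removed from a remainder of relative measure below $e^{-\eps\sqrt n}$. Hence $\ell_A+\ell_B\le(c+5\eps)\sqrt n$ with probability $1-o(1)$.

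By (b), Jensen's inequality and \eqref{eq:mass} at $t=\pm1$, we have $\E e^{u|\delta|}=O(1)$. Since $\delta\to0$ uniformly, $u\delta^2\to0$ in probability. It also follows from (b) that $(Z,V)$ is tight, and that $e^{tZ-t^2V/2}$ is bounded in $L^{1/|t|}$ for $0<|t|<1$. Therefore, by (c), every subsequential limit in law satisfies
$$V\le V_*:=2(c+5\eps)^2,\qquad \E e^{tZ-t^2V/2}=1\quad(|t|<1).$$
For such a limit, put $Z_*=Z+\sqrt{V_*-V}\,g$ with an independent standard normal $g$. Then $\E e^{tZ_*}=e^{t^2V_*/2}$ for $|t|<1$, so $Z_*\sim\mathcal N(0,V_*)$. Since $e^{\pm Z-V/2}=\E[e^{\pm Z_*-V_*/2}\mid Z,V]$,
$$\tfrac12\E e^{-|Z|-V/2}\ge\tfrac12\E e^{-|Z_*|-V_*/2}=\Phi(-\sqrt{V_*}).$$
Let $\eps\to0$.
\end{proof}

\section{Proofs}\label{sec:proofs}

We work along an arbitrary sequence of data as in Proposition \ref{prop:pieces}, which gives the asserted uniformity. Note that $N\ge\sqrt n/K$, $L\le K^2N$ and $N=o(n)$. The positive constants $C,c$ may depend on $K$ and $\eps$, and may change between occurrences.

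Let $\gamma$ be the standard Gaussian measure in any dimension. The Hermite tensors are defined by $e^{\ip zx-|z|^2/2}=\sum_k\ip{\He_k(x)}{z^{\otimes k}}/k!$. Matrices and tensors carry the Hilbert--Schmidt norm. With $a_k(f)=\int f\,\He_k\,d\gamma$, Parseval's identity reads $\int fg\,d\gamma=\sum_k\ip{a_k(f)}{a_k(g)}/k!$. The Ornstein--Uhlenbeck operator $U_\rho$ multiplies $a_k$ by $\rho^k$. For a symmetric matrix $\Sigma$, let $\Pi_k(\Sigma)$ be the sum, over all pairings of $k$ slots, of the tensor with a copy of $\Sigma$ on each pair. It vanishes for odd $k$.

We write $\Ent$ for relative entropy, and use three standard inequalities:
\begin{itemize}
\item Gibbs: $\int\psi\,d\nu\le\Ent(\nu|\mu)+\log\int e^\psi d\mu$.
\item Nelson \cite{nelson}: $\norm{U_\rho f}_q\le\norm f_p$ if $1<p\le q$ and $\rho^2\le(p-1)/(q-1)$.
\item Borell \cite{borell}: $\int\log U_\rho g\,d\gamma\ge2\log\int\sqrt g\,d\gamma$ if $g\ge0$ and $\rho^2\le1/2$.
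\end{itemize}

Call a random vector $X$ {\it $(T,D)$-regular around $m$} if its density with respect to $\gamma$ is at most $e^{CT}$, if $|m|^2\le CT$, and if
$$\bP(|\ip e{X-m}|\ge t)\le e^{D-t^2/C}\qquad(|e|=1,\ t\ge0).$$
We always assume $1\le D\le T^{1/4}$. Conditioning on an event of probability $e^{-D'}$ replaces $D$ by $D+D'$. The density $f$ of $X-m$ is at most $e^{CT-\ip mx}$, so $\norm f_2^2=\E f(X-m)\le e^{CT}$.

\begin{lemma}\label{lem:hermite}
If $X$ is $(T,D)$-regular around $m$, then for all $k\ge1$ and every complex random variable $w$,
$$\norm{\E[w\,\He_k(X-m)]}\le\norm w_2\sqrt{k!}\,\big(C(1+T/k)\big)^{k/4}.$$
\end{lemma}

\begin{proof}
Let $\mu=f\gamma$ be the law of $X-m$.

{\it Step 1: entropy.} Let $x\sim\nu$, where $\Delta=\Ent(\nu|\mu)<\infty$. Let $\mathcal E(\tau)$ be the entropy of $\sqrt\tau x+\sqrt{1-\tau}G$ relative to $\gamma$. We claim that
\begin{equation}\label{eq:ent}
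\mathcal E(\tau)\le C\tau^2T+C\sqrt\tau(\Delta+D)\qquad(\tau\le1/4).
\end{equation}
By Gibbs' inequality, $\mathcal E(1)=\Delta+\int\log f\,d\nu\le2\Delta+CT$. Let $x_\tau$ be $\tau x$ plus an independent Brownian bridge. We use the standard properties of the F\"ollmer drift $v_\tau(x_\tau)=\E[x-x_\tau\mid x_\tau]/(1-\tau)$, see \cite{follmer,lehec}. It is a martingale, $x_\tau-\int_0^\tau v$ is a Brownian motion, and $\mathcal E(\tau)=\frac12\int_0^\tau\beta$, where $\beta(\tau)=\E|v_\tau|^2$. In particular $\beta$ is nondecreasing and $\beta(1/2)\le4\mathcal E(1)$.

Relative to two independent Gaussians, the increments $y_1=x_\tau$ and $y_2=x_{2\tau}-x_\tau$ have a density that depends only on $y_1+y_2$. So they are exchangeable, and their mutual information is at most $\mathcal E(2\tau)\le\tau\beta(2\tau)$. Expanding $\E|v_{2\tau}(y_1+y_2)-v_\tau(y_1)-v_\tau(y_2)|^2\ge0$ gives
$$\beta(\tau)\le\tfrac12\beta(2\tau)+\E\ip{v_\tau(y_1)}{v_\tau(y_2)}.$$
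The vector $\Xi=2(x_1-x_{1/2})$ has law $\nu*\gamma$, and $v_\tau(y_1)=\E[\Xi\mid y_1]$. Draw $\Xi'$ from the law of $\Xi$ given $y_1$, conditionally independently of $y_2$. By the chain rule and data processing, the law of $\Xi'$ given $y_2$ has average entropy at most $\tau\beta(2\tau)+\Delta$ relative to $\mu*\gamma$. Regularity gives $\int e^{\ip ez^2/C}d(\mu*\gamma)(z)\le e^{CD}$ for unit $e$. By Gibbs' inequality, the mean of any law $\pi$ therefore has squared norm at most $C(\Ent(\pi|\mu*\gamma)+D)$. Hence
$$\E\ip{v_\tau(y_1)}{v_\tau(y_2)}=\E\ip{\E[\Xi'\mid y_2]}{v_\tau(y_2)}\le C\sqrt{\beta(2\tau)\big(\tau\beta(2\tau)+\Delta+D\big)}.$$
It follows that
$$\frac{\beta(\tau)}\tau\le(1+C\sqrt\tau)\frac{\beta(2\tau)}{2\tau}+C(\Delta+D)\tau^{-3/2}.$$
Iterate until the time lies in $(1/4,1/2]$. The factors $1+C\sqrt{2^j\tau}$ have a bounded product, so $\beta(\tau)\le C\tau T+C(\Delta+D)\tau^{-1/2}$. This proves \eqref{eq:ent}.

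{\it Step 2: from entropy to $L^2$.} For small $r$, put $F=U_{\sqrt r}f$, $e^\Lambda=\norm F_2^2$, $\psi=U_rf$ and $\nu=e^{-\Lambda}\psi\mu$. Then $\nu$ is a probability measure and $\Delta=\int\log\psi\,d\nu-\Lambda$. This is finite because $\psi\in L^3(\gamma)$. Let $x\sim\nu$ and
$$z=\sqrt{2r}\,x+\sqrt{1-2r}\,G,\qquad z'=(z+G')/\sqrt2,$$
with independent standard Gaussians $G,G'$. Given $x$, the squared correlation of $z$ and $z'$ is at most $1/2$, and $\E[F(z')\mid x]=\psi(x)$. Apply Borell's inequality conditionally on $x$, and then Gibbs' inequality:
$$2(\Delta+\Lambda)=2\E\log\psi(x)\le\E\log\big(U_{1/\sqrt2}F^2\big)(z)\le\mathcal E(2r)+\Lambda.$$
For $r\le c$ the coefficient of $\Delta$ in \eqref{eq:ent} is at most $2$. Thus $\Lambda\le C(r^2T+\sqrt rD)$.

{\it Step 3: weights.} We may assume that $w$ is a function of $X-m$. Since $|U_{\sqrt r}(wf)|^2\le F\cdot U_{\sqrt r}(|w|^2f)$, the inequalities of Nelson and H\"older give
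$$\norm{U_{\sqrt{r/3}}(wf)}_2\le\norm{U_{\sqrt r}(wf)}_{4/3}\le\norm w_2e^{\Lambda/4}.$$
Take $r=\min\{c,\sqrt{k/T}\}$, so that $\Lambda\le Ck$, and keep only the term of degree $k$ on the left.
\end{proof}

The next lemma produces regular vectors.

\begin{lemma}\label{lem:extract}
Let $\Psi$ be an integrable random vector on a non-atomic probability space, and let $D\ge1$, $M>0$. Suppose that $|\E[\Psi\mid E]|^2\le M$ whenever $\bP(E)\ge e^{-3D}$. Then there are an event $E_*$ with $\bP(E_*)\ge e^{-D}/2$ and a vector $z$ with $|z|^2\le M$ such that
$$\bP\big(|\ip e{\Psi-z}|\ge t\mid E_*\big)\le2\max\{e^{-D},e^{4-Dt^2/(2M)}\}\qquad(|e|=1,\ t\ge0).$$
\end{lemma}

\begin{proof}
Put $s=2M/D$. Among events of probability at least $e^{-3D}$, choose $E_0$ maximizing $|\E[\Psi\mid E]|^2+s\log\bP(E)$ to within $s/2$. Comparison with the whole space gives $\bP(E_0)\ge e^{-D}$. Let $z=\E[\Psi\mid E_0]$ and $Y=\ip z{\Psi-z}$. If $E\subseteq E_0$ has relative probability $p\ge e^{-2D}$, then
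\begin{equation}\label{eq:max}
|\E[\Psi\mid E]-z|^2+2\E[Y\mid E]\le s\big(\log(1/p)+1/2\big).
\end{equation}
Let $E_*$ be a half of $E_0$ on which $Y$ is largest. By \eqref{eq:max}, $\E[Y\mid E_*]\le s$. Since $\E[Y\mid E_0]=0$, the mean of $Y$ on the other half is at least $-s$. So $Y\ge-s$ on $E_*$. If $\{\ip e{\Psi-z}\ge t\}$ has relative probability $e^{-r}\ge e^{-D}$ in $E_*$, then \eqref{eq:max} gives $t^2\le s(r+4)$.
\end{proof}

We use this lemma in two ways. First, let $\theta$ be a random point of $S^{n-1}$ or $S^{n-2}$ with density at most $e^{CT}$, where $T\to\infty$. The marginals of $\sqrt n\theta$ have tails at most $e^{CT-ct^2}$, so the lemma applies with $M=CT$ and $D=\eps T/2$. Use its conclusion for $t^2=O(T)$ and the preceding tail bound for larger $t$. After conditioning on an event of probability at least $e^{-\eps T}$, we get
\begin{equation}\label{eq:subg}
\bP(|\ip e{\sqrt n\theta-z}|\ge t)\le Ce^{-t^2/C},\qquad|z|^2\le CT.
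\end{equation}

Second, call $\Psi$ {\it stable} if there is a bounded deterministic $z$ such that $\ip e{\Psi-z}\to0$ in probability, uniformly over unit $e$. If $M=O(1)$ and $D\to\infty$, the lemma makes $\Psi$ stable on $E_*$. When the marginals of a stable vector are bounded in $L^2$, the convergence holds in $L^1$ and we may take $z=\E\Psi$.

The following lemma is in the spirit of Marcinkiewicz's theorem \cite{marc}. It uses contractions as in the fourth moment theorem \cite{np}.

\begin{lemma}\label{lem:wick}
Let $X$ be $(T,D)$-regular around $m$, with $T\to\infty$. Suppose that $\Psi_j=T^{-j/4}\He_j(X-m)$ is stable for each fixed $j$. Then $\E\Psi_k=\Pi_k(\E\Psi_2)+o(1)$ for each fixed $k$.
\end{lemma}

\begin{proof}
Put $s_j=\E\Psi_j$. A division of the slots of a tensor into two groups makes it a matrix. The operator norm of this matrix is at most the norm of the tensor, and is multiplicative under tensor products.

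For symmetric unit tensors $\tau,\tau'$, the product formula for Hermite polynomials is
$$\ip\tau{\Psi_j}\ip{\tau'}{\Psi_k}=\sum_r r!\binom jr\binom kr T^{-r/2}\ip{\tau\otimes_r\tau'}{\Psi_{j+k-2r}},$$
where the $r$-fold contractions $\tau\otimes_r\tau'$ have norm at most $1$. By Lemma \ref{lem:hermite}, the marginals of each $\Psi_j$ are bounded in $L^2$. By the formula, they are also bounded in $L^4$. Taking expectations and using stability, we see that $s_{j+k}-s_j\otimes s_k$ has operator norm $o(1)$ across the division $j\,|\,k$.

Define bounded symmetric tensors $\kappa_j$ recursively by $s_k=\sum_P\kappa_P$. Here $P$ runs over the partitions of the $k$ slots, and $\kappa_P$ has a copy of $\kappa_{|J|}$ on each block $J$. The difference $s_{j+k}-s_j\otimes s_k$ is the sum of the $\kappa_P$ for which some block meets both sides. By induction on the order, each $\kappa_j$ has operator norm $o(1)$ across every nontrivial division.

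If $P\ne P'$, then some block $J$ of one partition, say $P'$, splits a block of the other. Across $J\,|\,J^c$, the tensor $\kappa_{P'}$ has rank at most one and $\kappa_P$ has operator norm $o(1)$. Hence $\ip{\kappa_P}{\kappa_{P'}}=o(1)$. Keep only the partitions into $k$ blocks of size $j$, and apply Lemma \ref{lem:hermite}:
$$\frac{\norm{\kappa_j}^{2k}}{k!\,(j!)^k}-o(1)\le\frac{\norm{s_{jk}}^2}{(jk)!}\le\Big(\frac C{jk}\Big)^{jk/2}.$$
So $\limsup\norm{\kappa_j}^2\le j!\,k\,(C/(jk))^{j/2}$ for every $k$. Letting $k\to\infty$ gives $\kappa_j\to0$ for $j\ge3$. Finally, $\norm{\kappa_1}\le C\sqrt D\,T^{-1/4}\to0$.
\end{proof}

We turn to the subspaces. Put $d=n/2$ and write $x=(x_1,x')\in\R\times\R^{n-1}$. Let $R=2P_H-I$, where $P_H$ is the projection onto $H$. Let $R'$ be the compression of $R$ to $e_1^\perp$, and write
$$Re_1=\Big(\delta_H,\sqrt{1-\delta_H^2}\;y\Big).$$
Under $\sigma_G$, the vector $y$ is uniform on $S^{n-2}$ and independent of $\delta_H$. The density of $\delta_H$ is proportional to $(1-\delta^2)^{n/4-1}$.

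Realize $H$ as the column span of an $n\times d$ standard Gaussian matrix, and let $x$ be this matrix applied to an independent uniform $a\in S^{d-1}$. The law of $(x,H)$ is rotation invariant, $x\in H$ and $x\sim\gamma$. So it is the law of $(x_+,H)$. Rotate $\R^d$ so that the first row of the matrix becomes $(h,0,\ldots,0)$, with $h\sim\chi_d$. The other rows form an independent standard Gaussian matrix $(g,Y)$ with first column $g$. Then
\begin{equation}\label{eq:model}
x_1=h\alpha,\qquad x'=(g,Y)a,\qquad a=(\alpha,\sqrt{1-\alpha^2}\,a''),
\end{equation}
where $a''$ is uniform on $S^{d-2}$.

Let $P_0$ be the projection onto the span of $Y$, which is $H\cap e_1^\perp$. Put $\xi=P_0g$ and $\chi^2=h^2+|g-\xi|^2$. Given $Y$, the vector $g-\xi$ is standard Gaussian in a space of dimension $d$, and $H$ is the orthogonal sum of the span of $Y$ and the line through $(h,g-\xi)$. Therefore
\begin{equation}\label{eq:lift}
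h=\chi\sqrt{\tfrac{1+\delta_H}2},\qquad g=\chi\sqrt{\tfrac{1-\delta_H}2}\,y+\xi,\qquad2P_0=I+R'-(1-\delta_H)yy^T.
\end{equation}
Given $H$, the variables $\chi,\xi,Y$ are independent. Moreover $\chi\sim\chi_n$, $\xi\sim\mathcal N(0,P_0)$, and $YY^T$ is a Wishart matrix on $H\cap e_1^\perp$ with $n-1$ degrees of freedom. Put $\zeta=\chi-\sqrt n$. It is uniformly sub-Gaussian and tends in law to $\mathcal N(0,1/2)$.

Call $B\subseteq G_{n/2}$ {\it admissible} if $\sigma_G(B)\ge e^{-CN}$ and there are $\delta\in[-1,1]$ and $\bar y\in\R^{n-1}$ such that, with $y_0=\sqrt n(y-\bar y)$,
$$|\delta_H-\delta|\le1/n\ \text{ on }B,\qquad|\bar y|^2\le C/L,\qquad\bP(|\ip e{y_0}|\ge t\mid B)\le n^Ce^{-t^2/C}\quad(|e|=1).$$
The density of $\delta_H$ gives
\begin{equation}\label{eq:delta}
\sigma_G(|\delta_H-\delta|\le1/n)\le Ce^{-n\delta^2/4},
\end{equation}
so $|\delta|\le CL^{-1/2}$. From now on, expectations of functions of $(h,g,Y)$ are conditioned on $H\in B$. Put
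$$\bar g=\sqrt{n(1-\delta)/2}\;\bar y,\qquad W=(g-\bar g,Y).$$

Given an admissible $B$, the matrix $(g,Y)$ is $(N,C\log n)$-regular around $(\bar g,0)$. Indeed, its density is at most $e^{CN}$, and
\begin{equation}\label{eq:g}
g-\bar g=\sqrt{(1-\delta)/2}\;y_0+sy+\xi,\qquad|s|\le|\zeta|+1,\quad\E[s\mid H]=O(n^{-1/2}).
\end{equation}
This gives the tails of $g-\bar g$. The law of $Y$ is invariant under right multiplication by a Haar orthogonal matrix $O$. For $\norm\Theta=1$, the standard sub-Gaussian bound for $O$ gives $\bP(|\ip\Theta{YO}|\ge t\mid Y)\le2\exp(-cnt^2/\norm Y_{op}^2)$. Also $\norm Y_{op}\le3\sqrt n$ except with probability $e^{CN-cn}$. These facts handle $t\le\sqrt n$, and the density bound handles $t>\sqrt n$.

For complex $\alpha$ with $|\alpha|\le Cn^{-1/4}$, let $\tau_k=\E_{a''}a^{\otimes k}$, with $a$ as in \eqref{eq:model}. This is a polynomial in $\alpha$. If $\tilde a''$ is an independent copy of $a''$, then
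\begin{equation}\label{eq:tau}
\norm{\tau_k}^2\le\E\big(|\alpha|^2+2|\ip{a''}{\tilde a''}|\big)^k\le(Ck/n)^{k/2}.
\end{equation}
Let $\sB_k^\alpha$ be the tensor obtained by contracting the $k$ column indices of $\He_k(W)$ with $\tau_k$. By Lemma \ref{lem:hermite},
\begin{equation}\label{eq:B}
\norm{\E[w\,\sB_k^\alpha]}\le\norm w_2\sqrt{k!}\,\big(C(k+N)/n\big)^{k/4}.
\end{equation}
For fixed $k$ this is $O(L^{-k/4})\norm w_2$. The next lemma is proved in Appendix \ref{app:est}.

\begin{lemma}\label{lem:second}
Let $B$ be admissible, and let $\alpha$ be real with $|\alpha|\le Cn^{-1/4}$. Uniformly over symmetric $Q$ with $\norm Q=1$,
$$\E\Big|\Big\langle Q,\ \sB_2^\alpha-\big(1-\tfrac{\alpha^2}2\big)R'-\tfrac{\alpha^2}2\big((1-\delta)(y_0y_0^T-I)-\delta I\big)\Big\rangle\Big|=o(L^{-1/2}).$$
\end{lemma}

Use this with $\alpha=0$ and with $\alpha=n^{-1/4}$, together with \eqref{eq:B} and $\norm{\delta I}\le C\sqrt N$. It shows that
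$$\Psi=\big(\sqrt L\,R',\ N^{-1/2}(y_0y_0^T-I)\big)$$
has bounded mean on every admissible set. Call $B$ {\it good} if it is admissible and $\Psi$ is stable on it.

Every $B_0$ of measure at least $e^{-KN}$ contains a good set of relative measure at least $e^{-\eps N}$. To find it, restrict $\delta_H$ to an interval of length $2/n$ by pigeonholing. Next apply \eqref{eq:subg} to $y$, with $T=N$ and with $\eps/2$ in place of $\eps$. The resulting set is admissible, and so are its subsets of relative measure at least $n^{-3}$. Finally apply Lemma \ref{lem:extract} to $\Psi$ with $D=\log n$.

\begin{lemma}\label{lem:bob}
Let $B$ be good, and let $\alpha$ be real with $|\alpha|\le Cn^{-1/4}$. If $w\ge0$ and $\norm w_4\le C$, then for each fixed $k$,
$$\E[w\,\sB_k^\alpha]=(\E w)\,\Pi_k(\E\sB_2^\alpha)+o(L^{-k/4}).$$
\end{lemma}

\begin{proof}
By Lemma \ref{lem:second}, $\sqrt L\,\sB_2^\alpha$ is stable. By \eqref{eq:B}, its marginals deviate from their means by at most some $\eta_n\to0$ in $L^1$. Choose $D\to\infty$ with $D\le\log n$ and $e^{2D}\eta_n\to0$.

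Let $E$ be an event of probability at least $e^{-D}$, and put $\Psi_j=N^{-j/4}\He_j(W)$. By Lemma \ref{lem:hermite}, the vector $(\Psi_j/\sqrt{j!})_{1\le j\le N}$ satisfies the hypothesis of Lemma \ref{lem:extract} on $E$, with $M=\sum_j(C/j)^{j/2}$. We obtain $E'\subseteq E$ of probability at least $e^{-2D}/2$ on which Lemma \ref{lem:wick} applies. Thus
$$\E[\Psi_k\mid E']=\Pi_k(\E[\Psi_2\mid E'])+o(1),\qquad\E[\sB_2^\alpha\mid E']=\E\sB_2^\alpha+o(L^{-1/2}).$$

Contract the first identity with $n^{k/4}\tau_k$. Let $J=\sqrt n(1-\alpha^2)I''/(d-1)$, where $I''$ projects onto the last $d-1$ coordinates. Then $\norm J\le C$ and $\norm J_{op}\to0$. By the formula for spherical moments, $n^{k/4}\tau_k$ is, up to $o(1)$, a sum over partitions of the slots into singletons and pairs. Each singleton carries $n^{1/4}\alpha e_1$ and each pair carries $J$.

Consider one such partition and one pairing $P$ from $\Pi_k$. If some copy of $J$ does not lie on a pair of $P$, then a pair of $P$ splits it. Test against a unit tensor in the row indices, and divide the slots into that pair and the rest. As in Lemma \ref{lem:wick}, the contraction has norm $O(\norm J_{op})$. The remaining partitions together put $\sqrt n\alpha^2e_1e_1^T+J=\sqrt n\,\tau_2$ on each pair of $P$. Hence
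$$\E[\sB_k^\alpha\mid E']=\Pi_k(\E\sB_2^\alpha)+o(L^{-k/4}).$$

Any event is a disjoint union of such sets $E'$ and a remainder of probability below $e^{-D}$. The remainder is negligible by \eqref{eq:B}. This proves the lemma uniformly for indicators. In general, write $w=\int_0^\infty1_{\{w>r\}}dr$ and use dominated convergence, with \eqref{eq:B} and $\bP(w>r)\le Cr^{-4}$.
\end{proof}

Now let $X\in\R^n$ be $(L,C)$-regular around $m=|m|e_1$, and put $\tilde X=X-m$. Let $\varphi_{b,\Sigma}$ be the density of $\mathcal N(b,I+\Sigma)$ with respect to $\gamma$.

\begin{lemma}\label{lem:gauss}
Suppose that $|b|\le C$ and $\norm\Sigma\le CL^{-1/2}$, and put
$$\Lambda_{b,\Sigma}=\ip b{\tilde X}-\tfrac12|b|^2+\tfrac12\ip\Sigma{\tilde X\tilde X^T-I}.$$
Then $|\Lambda_{b,\Sigma}|$ has bounded exponential moments of every fixed order. If $\tilde b=b+o(1)$, then $\varphi_{\tilde b,\Sigma}(\tilde X)-e^{\Lambda_{b,\Sigma}}\to0$ in $L^1$.
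\end{lemma}

\begin{proof}
We have $a_k(\varphi_{0,\Sigma})=\Pi_k(\Sigma)$ and
\begin{equation}\label{eq:Pi}
\norm{\Pi_k(\Sigma)}\le\sqrt{k!}\,(C/L)^{k/4}.
\end{equation}
Parseval's identity and Lemma \ref{lem:hermite} give $\E\varphi_{0,\Sigma}(\tilde X)\le C$. If $I+\Sigma_1=(I-\Sigma)^{-1}$, then $e^{\ip\Sigma{xx^T-I}/2}=(1+o(1))\varphi_{0,\Sigma_1}(x)$. Applied to fixed multiples of $\pm\Sigma$, this bounds the exponential moments of the quadratic term. The linear term is sub-Gaussian. Finally, $\log\varphi_{\tilde b,\Sigma}(\tilde X)=\Lambda_{b',\Sigma'}+o(1)$ with $b'=b+o(1)$ and $\Sigma'=\Sigma+O(1/L)$. So it differs from $\Lambda_{b,\Sigma}$ by $o(1)$ in probability, and the moment bounds give uniform integrability.
\end{proof}

For a good set $B$, let $\Gamma$ be the covariance matrix of $\chi'y$, where $\chi'\sim\chi_{n-1}$ is independent of $y$. Since $\Gamma=(n-1)\mathrm{Cov}(y)+\mathrm{Var}(\chi')\,\E y\,\E y^T$, we have $\norm{\Gamma-\E y_0y_0^T}=O(\log n)$. In particular $\norm{\Gamma-I}\le C\sqrt N$. Put
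$$b=|m|(\delta,\bar y),\qquad\Sigma=\E R'+\frac{|m|^2}n(\Gamma-I-\delta I).$$
Then $|b|\le C$ and $\norm\Sigma\le CL^{-1/2}$. We extend $\Sigma$ to $\R^n$ by $\Sigma e_1=0$.

\begin{proposition}\label{prop:formula}
Let $F$ be the density of $X$ with respect to $\gamma$, and let $B$ be good. Then
$$\E[F(x_+)\mid H\in B]=\exp\Big(\frac{\delta|m|^2}2-\frac{|m|^4}{4n}\Big)\big(\E\varphi_{b,\Sigma}(\tilde X)+o(1)\big).$$
\end{proposition}

\begin{proof}
The prefactor is at least $e^{-C\sqrt L}$, so additive errors $O(e^{-L})$ are negligible. Given $H$, both $x_1$ and $\zeta$ are uniformly sub-Gaussian, and $F\le e^{CL}$. For a large constant $M$, we may therefore restrict to
$$\mathcal R=\{|x_1|\le M\sqrt L,\ |\zeta|\le M\sqrt L\}.$$
We also take $M\sqrt L\ge2|m|$. Put $\alpha_*=4M\sqrt{L/n}$, so that $|x_1/h|\le\alpha_*/2$ on $\mathcal R$.

{\it Step 1: expansion.} Fix $x_1$ and $h$ in \eqref{eq:model}, and hence $\alpha=x_1/h$. Then $x'=Wa+\alpha\bar g$. Since $|a|=1$, the function $W\mapsto\E_{a''}F(x_1,Wa+\alpha\bar g)$ has Hermite tensors
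$$\Big(\int F(x_1,z)\sA_k^\alpha(z)\,d\gamma(z)\Big)\otimes\tau_k,\qquad\sA_k^\alpha(z)=e^{\alpha\ip{\bar g}z-\alpha^2|\bar g|^2/2}\,\He_k(z-\alpha\bar g).$$
This function is integrated, with respect to $\gamma(dW)$, against
$$\sigma_G(B)^{-1}\,1_{\{H\in B,\ |\zeta|\le M\sqrt L\}}\,e^{-\ip{\bar g}{We_1}-|\bar g|^2/2},$$
whose $L^2$ norm is at most $e^{CN}$. Apply Parseval's identity. Let $k_0=\lfloor c_0n\rfloor$ with $c_0$ small. For $k>k_0$, the estimate in \eqref{eq:tau} gives $\norm{\tau_k}^2\le\E|\ip a{\tilde a}|^{k_0}\le e^{-cn}$. So these degrees contribute at most $e^{CL+CN-cn}$.

Let $\omega(x_1,h)$ be the density of $x_1$ given $h$, with respect to $\gamma$. Take $X$ independent of $(h,g,Y)$, and evaluate $\mathcal R$ at $x_1=X_1$. Integrating over $x_1$ and $h$ gives
\begin{equation}\label{eq:expand}
\E[F(x_+)\mid B]=\E\big[1_{\mathcal R}\,\omega(X_1,h)\,\mathcal K_{X_1/h}\big]+O(e^{-L}),\qquad\mathcal K_\alpha=\sum_{k\le k_0}\frac{\ip{\sA_k^\alpha(X')}{\sB_k^\alpha}}{k!}.
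\end{equation}

{\it Step 2: freezing $\alpha$.} With bilinear pairings, $\mathcal K_\alpha$ is entire in $\alpha$. For complex $|\alpha|\le\alpha_*$ we have $|\alpha\bar g|\le C$, so the exponential factor in $\sA_k^\alpha(X')$ is bounded in $L^4$. Expand $\He_k(X'-\alpha\bar g)$ by the binomial formula and apply Lemma \ref{lem:hermite} to each term. Since $(1+L/k)^k$ increases with $k$,
\begin{equation}\label{eq:A}
\norm{\E[w\,\sA_k^\alpha(X')]}\le C\norm w_4\sqrt{k!}\,\big(C(1+L/k)\big)^{k/4}.
\end{equation}
Let $w=w(X)$ and $w'=w'(h,g,Y)$. By \eqref{eq:B} and \eqref{eq:A}, the term of degree $k\ge1$ in $\E[ww'\mathcal K_\alpha]$ is at most
\begin{equation}\label{eq:term}
C\norm w_4\norm{w'}_4\Big(C\Big(\frac kn+\frac1L+\frac Ln+\frac1k\Big)\Big)^{k/4}\le C2^{-k}\norm w_4\norm{w'}_4
\end{equation}
in absolute value, provided $c_0$ is small. The final bound also holds for $k=0$. Write $\mathcal K_\alpha=\sum_j(\alpha/\alpha_*)^j\mathcal K^{(j)}$. Cauchy's estimate gives $|\E[\Omega\,\mathcal K^{(j)}]|\le C\norm\Omega_\otimes$, where $\norm\Omega_\otimes$ is the infimum of $\sum_i\norm{w_i}_4\norm{w_i'}_4$ over representations $\Omega=\sum_iw_iw_i'$. Put $\alpha_0=|m|/\sqrt{d(1+\delta)}$ and
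$$\omega_1=\exp\Big(\delta|m|\tilde X_1-\frac{\delta^2|m|^2}2-\frac{|m|^4}{2n}\Big),\qquad\omega_2=\exp\Big(\frac{\zeta|m|^2}{\sqrt n}\Big).$$
In Appendix \ref{app:est} we check that $\Omega_j=1_{\mathcal R}\,e^{-\delta|m|^2/2}\,\omega(X_1,h)\,(X_1/(h\alpha_*))^j$ satisfies
\begin{equation}\label{eq:weights}
\norm{\Omega_j}_\otimes\le C2^{-j},\qquad\norm{\Omega_j-(\alpha_0/\alpha_*)^j\omega_1\omega_2}_\otimes\to0\quad\text{for each fixed }j.
\end{equation}
Thus \eqref{eq:expand} equals $e^{\delta|m|^2/2}\big(\E[\omega_1\omega_2\mathcal K_{\alpha_0}]+o(1)\big)$.

{\it Step 3: evaluation.} Lemma \ref{lem:second} gives $\E\sB_2^{\alpha_0}=\Sigma+o(L^{-1/2})$. Apply Lemma \ref{lem:bob} in each fixed degree. The tails of the series are controlled by \eqref{eq:Pi}, \eqref{eq:A} and \eqref{eq:term}. We get
$$\E[\omega_1\omega_2\mathcal K_{\alpha_0}]=\E\omega_2\sum_{k\ge0}\frac{\ip{\E[\omega_1\sA_k^{\alpha_0}(X')]}{\Pi_k(\Sigma)}}{k!}+o(1)=\E\omega_2\cdot\E\big[\omega_1\varphi_{\alpha_0\bar g,\Sigma}(X')\big]+o(1),$$
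by Parseval's identity. Finally, $\E\omega_2=e^{|m|^4/(4n)}+o(1)$ and $(\delta|m|,\alpha_0\bar g)=b+o(1)$. Lemma \ref{lem:gauss} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pieces}]
Apply \eqref{eq:subg} to $\theta\sim f\sigma$ with $T=L$. This gives the set $A$ and a center $m$. Rotate so that $m=|m|e_1$. Let $X=\rho\theta$, where $\theta\sim f_A\sigma$ and $\rho\sim\chi_n$ are independent. Since $X-m=(\sqrt n\theta-m)+(\rho-\sqrt n)\theta$, the vector $X$ is $(L,C)$-regular around $m$. Its density is $F(x)=f_A(x/|x|)$. Choose a good $B\subseteq B_0$ as above, and put $u=|m|^2/2$ and
$$Z=u\delta+\ip b{\tilde X}+\tfrac12\ip{\E R'}{X'X'^T-I},\qquad V=\frac{2u^2}n+|b|^2-\frac{2u}n\ip{\Gamma-I}{X'X'^T-I}.$$
Part (b) follows from Lemma \ref{lem:gauss}.

For (a), first let $t\ge0$. The left side is $\E[(U_{\sqrt t}F)(x_+)\mid B]$. The function $U_{\sqrt t}F$ is the density of $\sqrt tX+\sqrt{1-t}\,G$, which is regular around $\sqrt t\,m$. Apply Proposition \ref{prop:formula} to this vector, and use the identity $U_{\sqrt t}\varphi_{b,\Sigma}=\varphi_{\sqrt tb,t\Sigma}$. The result is
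$$e^{tu\delta-t^2u^2/n}\big(\E\varphi_{tb,\Sigma_t}(\tilde X)+o(1)\big),\qquad\Sigma_t=t\,\E R'+\frac{2ut^2}n(\Gamma-I-\delta I).$$
Now apply Lemma \ref{lem:gauss}. The exponent is $tZ-t^2V/2$, apart from the term $-t^2u\delta(|X'|^2-n+1)/n$. Since $|X|\sim\chi_n$, this term is $O(\sqrt{L/n})$ in probability, and uniform integrability lets us drop it. By (b) and Jensen's inequality, the additive error is a relative error $o(1)$. Replacing $H$ by $H^\perp$ preserves goodness, changes the signs of $\delta$, $\bar y$ and $R'$, and preserves $\Gamma$. This gives (a) for $t<0$.

For (c), the bound on $\delta$ is \eqref{eq:delta}. Since $\delta_H$ and $y$ are independent under $\sigma_G$, their relative entropies given $B$ add up to at most $\ell_B$. The first is at least $n\delta^2/4-C$. The second equals the entropy of $\chi'y$ relative to $\gamma$, which is at least that of the Gaussian with the same mean and covariance. As $|\E\chi'y|^2=n|\bar y|^2+o(N)$,
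\begin{equation}\label{eq:bobent}
\tr(\Gamma-I)-\log\det\Gamma\le2\ell_B-n\delta^2/2-n|\bar y|^2+o(N).
\end{equation}
The function $\sqrt{\det\Gamma}\,\exp(|m|x_1-u-\ip{\Gamma-I}{x'x'^T}/2)$ has $\gamma$-integral $1$. By Markov's inequality, its value at $X$ is at most $e^{\ell_A+\sqrt L}$ with probability $1-o(1)$. Also $|m|X_1=2u+o(L)$ in probability. Hence, with probability $1-o(1)$,
\begin{equation}\label{eq:aliceent}
-\ip{\Gamma-I}{X'X'^T-I}\le2\ell_A-2u+\tr(\Gamma-I)-\log\det\Gamma+o(L).
\end{equation}
The same argument with $I$ in place of $\Gamma$ gives $u\le\ell_A+o(L)$. Substitute \eqref{eq:bobent}, \eqref{eq:aliceent} and $|b|^2=2u(\delta^2+|\bar y|^2)$ into the definition of $V$. The terms with $\bar y$ cancel, and (c) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Caps are treated in Appendix \ref{app:est}. Suppose that the upper bound fails along a sequence with $L\to\infty$, and put $s=((\lambda-\eta)n-L^2)/(4L)$. Then $s>0$, so $L^2\le\lambda n$. The set where $I_+I_-<e^{-2\lambda}$ has measure greater than $e^{-s}$.

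Recall that $I_\pm\le e^L$. Divide this set into the class $\{I_+\le e^{-L-2\lambda}\}$ and $O(L)$ classes on each of which $\log I_+$ varies by at most $\eta$. Some class $B_0$ has measure at least $e^{-s-o(N)}$, and
\begin{equation}\label{eq:bad}
\sqrt{\E[I_+\mid B_0]\,\E[I_-\mid B_0]}\le e^{-\lambda+\eta/2}.
\end{equation}

Fix a small $\eps$ and a large $K=K(\lambda)$. Apply Proposition \ref{prop:pieces} repeatedly to cover all but $e^{-\eps L}$ of the measure $f\sigma$ by disjoint sets $A$. For each $A$, cover all but a fraction $e^{-\eps N}$ of $B_0$ by disjoint sets $B$. Every pair has $\ell_A\le(1+2\eps)L$ and $\ell_B\le s+3\eps N$. By (c), with probability $1-o(1)$,
$$\frac V2\le\frac{u(2\ell_A+4\ell_B-u)}n+o(1)\le\frac{\ell_A^2+4\ell_A\ell_B}n+o(1)\le\lambda-\eta+O_\lambda(\eps)+o(1).$$
The second inequality uses $u\le\ell_A+o(L)$. Give the pair $(A,B)$ the weight $p_{A,B}=\sigma_G(B)\sigma_G(B_0)^{-1}\int_Af\,d\sigma$. These weights sum to $1-o(1)$, and (a) gives
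$$\E[I_\pm\mid B_0]\ge(1-o(1))\sum_{A,B}p_{A,B}\,\E e^{\pm Z-V/2}.$$
By the Cauchy--Schwarz inequality, the left side of \eqref{eq:bad} is at least
$$(1-o(1))\sum_{A,B}p_{A,B}\,\E e^{-V/2}\ge e^{-\lambda+\eta-O_\lambda(\eps)-o(1)}.$$
For small $\eps$ this contradicts \eqref{eq:bad}.
\end{proof}

\appendix
\section{Protocol for VSP}\label{app:protocol}

The protocol is Raz's \cite{raz}, and we only compute its error. The public coins give $k=\lfloor e^{c\sqrt n}\rfloor$ independent standard Gaussian vectors. Alice sends the index of the vector $z$ that maximizes $\rho=\ip z\theta$. Bob answers ``$\theta\in H$'' if $z^TRz>0$.

Write $z=\rho\theta+z_\perp$. Then $\rho^2/\sqrt n\to2c$ in probability, and $z_\perp$ is a standard Gaussian vector in $\theta^\perp$. If $R\theta=\pm\theta$, then
$$\pm z^TRz=\rho^2\pm z_\perp^TRz_\perp.$$
The last term is a difference of independent $\chi^2_{n/2-1}$ and $\chi^2_{n/2}$ variables. Divided by $\sqrt{2n}$, it tends to a standard normal variable. So the error tends to $\Phi(-\sqrt2c)$, uniformly over inputs, at a cost of $c\sqrt n/\log2+O(1)$ bits. This completes the proof of Theorem \ref{thm:vsp}.

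\section{Asymptotic estimates}\label{app:est}

\begin{proof}[Proof of Lemma \ref{lem:second}]
With $g_0=g-\bar g$, we have
$$\sB_2^\alpha=\alpha^2g_0g_0^T+(1-\alpha^2)\frac{YY^T}{d-1}-I.$$
Given $H$, the variance of $\ip Q{YY^T}$ is at most $2n$. Given $H$, the vector $g_0$ is a $1$-Lipschitz image of a standard Gaussian vector. The Poincar\'e inequality and regularity give
$$\E\,\mathrm{Var}(g_0^TQg_0\mid H)\le4\E|Qg_0|^2\le C\log n.$$
So replacing $\sB_2^\alpha$ by $\E[\sB_2^\alpha\mid H]$ costs $O(\sqrt{(\log n)/n})=o(L^{-1/2})$.

We have $\E[YY^T\mid H]=(n-1)P_0$. By \eqref{eq:g} and $|y_0|\le2\sqrt n$, we also have $\E[g_0g_0^T\mid H]=\frac{1-\delta}2y_0y_0^T+P_0+O(1)$. Therefore
$$\E[\sB_2^\alpha\mid H]=\big(1-\tfrac{\alpha^2}2\big)(2P_0-I)+\tfrac{\alpha^2}2\big((1-\delta)(y_0y_0^T-I)-\delta I\big)+O(n^{-1/2}).$$
By \eqref{eq:lift}, it remains to bound $\E|y^TQy|$. The absolute values of the eigenvalues of $Q$ sum to at most $\sqrt n$, and the marginals of $y_0$ have second moments $O(\log n)$. Hence $\E|y^TQy|\le2|\bar y|^2+Cn^{-1/2}\log n=o(L^{-1/2})$.
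\end{proof}

\begin{proof}[Proof of \eqref{eq:weights}]
Put $p=X_1^2$, $q=d/h^2$, $p_0=|m|^2$ and $q_0=1/(1+\delta)$. The density of a coordinate on $S^{d-1}$ gives
$$\omega=\omega[p,q]=c_d\sqrt q\,(1-pq/d)^{(d-3)/2}e^{p/2},\qquad c_d\to1.$$
On $\mathcal R$ we have $p\le CL$ and $q\to1$ uniformly. By \eqref{eq:lift},
$$q=1-\delta+\delta^2-2\zeta/\sqrt n+o(1/L)(1+\zeta^2).$$
Consequently
$$\log\omega=\frac{p(1-q)}2-\frac{p^2}{2n}+o(1)=\frac{\delta|m|^2}2+\log\omega_1+\log\omega_2+o(1)(1+\tilde X_1^2+\zeta^2).$$
Let $\tilde\omega_1=e^{-\delta|m|^2/2}\omega[p,q_0]$ and $\tilde\omega_2=\omega[p_0,q]/\omega[p_0,q_0]$, each set to zero outside its range in $\mathcal R$. Since $\tilde X_1$ and $\zeta$ are sub-Gaussian, $\tilde\omega_i-\omega_i\to0$ in $L^r$ for every finite $r$. Moreover $\Omega_0=\tilde\omega_1\tilde\omega_2e^S$, where
$$S=-\frac{d-3}2\sum_{i\ge1}\frac{(p^i-p_0^i)(q^i-q_0^i)}{i\,d^i}.$$
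On $\mathcal R$ we have $|p-p_0|\le C\sqrt L|\tilde X_1|$ and $|q-q_0|\le C(1+|\zeta|)/\sqrt n$. So $S=\sum_ic_iw_iw_i'$, with $|w_i|\le|\tilde X_1|$, $|w_i'|\le1+|\zeta|$ and $\sum_i|c_i|\le C\sqrt{L/n}$. Expanding the exponential,
$$\norm{\Omega_0-\tilde\omega_1\tilde\omega_2}_\otimes\le\sum_{k\ge1}\frac{(C\sqrt{L/n})^k}{k!}\big\Vert\tilde\omega_1\tilde X_1^k\big\Vert_4\big\Vert\tilde\omega_2(1+|\zeta|)^k\big\Vert_4\to0,$$
because each of the two norms is at most $(Ck)^{k/2}$. This proves \eqref{eq:weights} for $j=0$. For general $j$, write
$$\frac{X_1}{h\alpha_*}=\frac{X_1}{2M\sqrt L}\cdot\frac{\sqrt n}{2h}.$$
On $\mathcal R$ the two factors are bounded by $1/2$ and $1$. They differ by $o(1)$ in probability from constants whose product is $\alpha_0/\alpha_*$. Both claims follow.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:main}]
Let $L\to\infty$ with $L^2\le\lambda n$. As $kr^2\to\infty$, integration by parts shows that the cap $\{\theta_1\ge r\}$ in $S^{k-1}$ has measure
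$$(1+o(1))\frac{(1-r^2)^{(k-1)/2}}{r\sqrt{2\pi k}}.$$
For our cap this gives $nr^2=(2+o(1))L$. Its sections by $H$ and $H^\perp$ are caps with $k=n/2$ and thresholds $r\sqrt{2/(1\pm\delta_H)}$. For $|\delta_H|\le CL^{-1/2}$ we obtain
$$\log I_\pm=\pm\frac{nr^2}2\cdot\frac{\delta_H}{1\pm\delta_H}-\frac{L^2}n+o(1),\qquad\log\sqrt{I_+I_-}=-L\delta_H^2-\frac{L^2}n+o(1).$$
Choose $\delta>0$ with $L\delta^2=\lambda+\eta/2-L^2/n$. For large $L$, we have $\sqrt{I_+I_-}<e^{-\lambda}$ whenever $\delta\le\delta_H\le\delta+1/n$. By the formula for the density of $\delta_H$, this event has probability $\exp(-n\delta^2/4-o(n/L))$, which gives the stated bound.
\end{proof}

\end{document}
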